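\documentclass{elsarticle}

\usepackage{amsmath,amssymb,amsthm}

\newcommand{\PL}{\mathsf{PL}}
\newcommand{\ED}{\mathsf{ED}}
\newcommand{\ID}{\mathsf{ID}}
\newcommand{\LCS}{\mathsf{LCS}}
\newcommand{\Ham}{\mathsf{Ham}}
\newcommand{\err}{\mathsf{err}}

\newtheorem{thrm}{Theorem}
\newtheorem{lemm}[thrm]{Lemma}

\begin{document}

\begin{frontmatter}

\title{A Time--Space Lower Bound for Context-Free Recognition,
Edit Distance and Palindromic Factorization with Errors}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We exhibit a context-free language that no deterministic random access
machine can recognize in $O(n)$ time with $o(n)$ bits of working space.
More precisely, with $S$ bits the time is
$\Omega(n\log(n/S)/\log\log(n/S))$. The language is binary and has a
linear grammar with three nonterminals, and the bound rests on no
hypothesis. We prove the same bound for deciding whether a binary string
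is within a given Hamming distance of a product of two palindromes and,
over a fixed alphabet, for edit distance, longest common subsequence and
longest palindromic subsequence.
\end{abstract}

\end{frontmatter}

\section{Introduction}

Factorizations into palindromes entered the study of algorithms through a
question about parsing: is there a context-free language that a random
access machine (RAM) cannot recognize in linear time? Products of
palindromes were the natural candidates, and one after another they turned
out to be easy. Knuth, Morris and Pratt~\cite{KMP77} recognized products
of even palindromes in linear time. Galil and Seiferas~\cite{GS78} did the
same for products of palindromes of length at least two, and Kosolobov,
Rubinchik and Shur~\cite{KRS15} for products of any fixed number of
palindromes. The last paper recounts this history and records that the
original question was still open.

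The palindromic length $\PL(w)$ is the least number of palindromes with
product $w$. Fici, Gagie, K\"arkk\"ainen and Kempa~\cite{FGKK14} and,
independently, I et al.~\cite{ISIBT14} computed it in $O(n\log n)$ time,
and Borozdin et al.~\cite{BKRS17} reduced the time to $O(n)$. For
factorizations with errors, see~\cite{AACIR17}. We write $\PL_e(w)$ for
the least palindromic length of a string obtained from $w$ by at most $e$
substitutions. For example, $\PL(0010110)=3$ and $\PL_1(0010110)=1$. Since
$\PL(w)\le2$ iff the reverse $w^R$ occurs in $ww$, the exact case of two
factors takes linear time and $O(\log n)$ bits~\cite{GS83}.

The classical lower bounds for context-free recognition concern Turing
machines and exploit their sequential access to
data~\cite{Cob66,Gal69}. With random access, strong bounds for
parsing~\cite{ABV18} and for edit distance and longest common
subsequence~\cite{BI18,BK15} are known under unproved hypotheses.
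Unconditional bounds are known for other problems when space is limited.
Ajtai~\cite{Ajt05} showed that a certain quadratic form in $n$ bits needs
superlinear time or linear space. Beame, Saks, Sun and Vee~\cite{BSSV03}
sharpened this to time $\Omega(n\sqrt{\log(n/S)/\log\log(n/S)})$ with $S$
bits. Kociumaka, Starikovskaya and Vildh{\o}j~\cite{KSV14} proved that
bound for longest common substring over an alphabet of size $n^2$. Their
hard problem is to decide whether two strings share a letter, which is
trivial over a fixed alphabet.

In this paper, we answer the parsing question for deterministic machines
with sublinear space. We show that a fixed binary linear language requires
time $\Omega(\Lambda)$ with $S$ bits of space, where
\[
\Lambda=\frac{n\log(n/S)}{\log\log(n/S)}
\]
and $n/S$ is at least an absolute constant (Theorem~\ref{thrm:cfl}). Thus
linear time forces $\Omega(n)$ bits, and $n^{0.99}$ bits force
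$\Omega(n\log n/\log\log n)$ time. We then prove the same bound for
deciding $\PL_e(w)\le2$ (Theorem~\ref{thrm:pal}), and for edit distance,
longest common subsequence and longest palindromic subsequence over a
fixed, though large, alphabet (Theorem~\ref{thrm:edit}). We know of no
earlier unconditional superlinear bound for any of these problems over a
fixed alphabet when the machine has random access and, say, $\sqrt n$ bits
of space. Our bounds charge one step for reading one letter. They do not
cover bounded-error randomized algorithms, and the question for
unrestricted space remains open.

We follow the method of embedded rectangles~\cite{BJS01,Ajt05,BSSV03},
which cuts a computation into phases and recombines inputs that lead to
the same states between phases. The version that we need is proved in full
in Section~\ref{sec:rect}. Our treatment of insertions and deletions
adapts the synchronization strings of Haeupler and Shahrasbi~\cite{HS17},
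which Bhattacharya et al.~\cite{BDG25} used to embed Hamming distance into
edit distance.

\section{Recombining Inputs}
\label{sec:rect}

We first fix the model, which is that of branching programs. An
\emph{algorithm} for inputs of a given length has a finite set of states,
one of them initial. A halting state carries an answer. Every other state
\emph{probes} one input position and has a successor for each letter that
may be found there. The algorithm uses space $S\ge1$ if it has at most
$2^S$ states, and time $T$ if it makes at most $T$ probes on every input.
A problem is solved in time $T$ and space $S$ for size $n$ if there is
such an algorithm for every choice of input lengths with sum at most $n$,
and every value of the parameter $e$ if there is one. A deterministic RAM
with a read-only input, stored one letter per cell, and $S\ge\log n$ bits
of working memory gives an algorithm with space $O(S)$, whatever its
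instruction set. Logarithms are binary unless written $\ln$.

We use two standard inequalities. The \emph{bounded differences
inequality}~\cite{McD89} concerns a function $f$ of $t$ independent
uniform bits that changes by at most one when a bit is flipped. It states
that $\mathrm E\exp(\theta(f-\mathrm Ef))\le\exp(\theta^2t/8)$ for all
real $\theta$. Hence $f$ deviates from its mean by at least $z$ in a given
direction with probability at most $\exp(-2z^2/t)$. \emph{Shearer's
inequality}~\cite{AS16} states that if every position of a random string
$\xi$ lies in exactly $m$ of the sets $A_1,A_2,\dots$, then
$\sum_iH(\xi[A_i])\ge mH(\xi)$. Here $H$ is entropy and $\xi[A]$ is the
restriction of $\xi$ to $A$. The same holds conditionally on another
random variable.

Throughout the paper, $k$ is a sufficiently large integer,
$\gamma=k^{-17k}$, $\varepsilon=1/200$, and
\[
n^{9/10}\le S\le\gamma^{12}n .
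\]
This loses no generality. Given $n$ and $S$ with $n/S$ large, replace $S$
by $\max(S,n^{9/10})$, which changes $\log(n/S)$ by a factor of at most
ten, and take the largest $k$ with $S\le\gamma^{12}n$. Then
$kn=\Omega(\Lambda)$. Each proof will choose positive integers $d$, $\ell$
and $N=d\ell$ with $n/50\le N\le n$ and $d\le\gamma^{-8}$, and show that
the time exceeds $kN$. Note that $n$ tends to infinity with $k$, and that
\begin{equation}
\label{eq:par}
\gamma\ge n^{-1/120},\qquad S\le\gamma^3\ell .
\end{equation}

Our hard instances are built from pairs $(x,y)$ of binary strings
$x[0..N-1]$ and $y[0..N-1]$. An algorithm on such pairs is \emph{cheap} if
it uses time $kN$ and space $S$. Each letter of an instance will depend on
at most one bit of $(x,y)$, so an algorithm for the instances with time
$kN$ and space $S$ gives a cheap algorithm. For $0\le c<d$, \emph{column}
$c$ consists of the $\ell$ positions of $x$ and the $\ell$ positions of
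$y$ that are congruent to $c$ modulo $d$. We need $d>1$ only in
Section~\ref{sec:edit}.

\begin{lemm}
\label{lemm:phases}
Let a sequence of at most $kN$ probes be divided into phases of at most
$\ell/k^4$ probes. There are a set $F$ of phases and a set $C$ of at least
$\gamma d$ columns such that, in each column of $C$,
\begin{enumerate}
\item[\rm(1)] at least $\gamma\ell$ positions of $x$ are probed in no
phase outside $F$;
\item[\rm(2)] at most $12\ell/k^3$ positions of $y$ are probed in the
phases of $F$.
\end{enumerate}
\end{lemm}

\begin{proof}
At least $d/2$ columns receive at most $2k\ell$ probes. In each of them,
at least $\ell/2$ positions of $x$ are probed at most $4k$ times. Let $i$
be one of these positions, of which there are at least $N/4$.

Put each phase into $F$ independently with probability $k^{-4}$. Call a
column \emph{light} if the phases of $F$ probe it at most $12\ell/k^3$
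times. With probability at least $k^{-16k}$, all phases that probe $i$ are
in $F$. Given this event, the expected number of probes by phases of $F$
to the column of $i$ is at most $4k\cdot\ell/k^4+2k\ell/k^4=6\ell/k^3$, so
the column is light with probability at least $1/2$.

Hence, for some $F$, the light columns contain at least
$k^{-16k}N/8\ge2\gamma N$ positions of $x$ that are not probed outside
$F$. Columns with fewer than $\gamma\ell$ such positions account for at
most $\gamma N$ of them. The rest occupy at least $\gamma d$ columns.
\end{proof}

The next lemma finds two sets of positions that can be varied
independently, and almost freely, without changing the answer.

\begin{lemm}
\label{lemm:rect}
Suppose that a cheap algorithm gives the same answer on a set $J$ of at
least $2^{2N-S}$ pairs. Then there are a set $A$ of positions of $x$, a
set $B$ of positions of $y$ and a non-empty set $R\subseteq J$ with the
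following properties, where $X$ and $Y$ are the sets of first and second
components of $R$.
\begin{enumerate}
\item[\rm(1)] We have $|A|\ge\gamma^2N/3$. For some
$m'\ge m\ge\gamma\ell/3$, each column contains either exactly $m$
positions of $A$ and $m'$ of $B$, or no position of either.
\item[\rm(2)] The strings of $X$ agree outside $A$, those of $Y$ agree
outside $B$, and the algorithm gives the same answer on all of
$X\times Y$.
\item[\rm(3)] For each $(x,y)\in R$, at least $2^{(1-\varepsilon)|A|}$
strings $x'$ have $(x',y)\in R$, and at least $2^{(1-\varepsilon)|B|}$
strings $y'$ have $(x,y')\in R$.
\end{enumerate}
\end{lemm}

\begin{proof}
Divide each computation into $r=2k^5d$ phases of $\lfloor\ell/k^4\rfloor$
steps, letting a halted computation stay in its state. This covers $kN$
probes. The \emph{trace} of an input is the list of states at the ends of
the phases, and it determines the answer. Choose $F$ and $C$ for each
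input of $J$ by Lemma~\ref{lemm:phases}. There are at most $2^{rS+r+d}$
possibilities for the trace, $F$ and $C$. Thus all three are constant on
some $J'\subseteq J$ with $|J'|\ge2^{2N-K}$, where $K=4rS$. Fix them, and
put
\begin{gather*}
h=|C|,\quad u=\lceil\gamma\ell\rceil,\quad
v=\lceil(1-12/k^3)\ell\rceil,\\
m=\lfloor\gamma\ell/2\rfloor,\quad m'=k^2m,\quad a=hm,\quad b=hm' .
\end{gather*}
By~\eqref{eq:par}, $m\ge\gamma\ell/3$, $a\ge\gamma^2N/3$ and
$K\le8k^5\gamma^3N\le a/k$. Also $m'\le\ell/k^3$.

To \emph{replay} a phase on an arbitrary input $z$, we run that phase on
$z$ from the starting state prescribed by the fixed trace. An input has
the fixed trace iff every replay ends in the prescribed state. Call $A$
\emph{admissible} for $z$ if it is obtained by choosing, in each column of
$C$, $m$ of the first $u$ positions of $x$ that are not probed in the
replays of the phases outside $F$. If some column of $C$ has fewer than
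$u$ such positions, no set is admissible. Define admissible sets $B$ in
the same way, choosing $m'$ of the first $v$ positions of $y$ that are not
probed in the replays of the phases in $F$.

Changing $z$ inside an admissible $A$ does not affect the replays outside
$F$, and so leaves $A$ admissible. Likewise, changing $z$ inside an
admissible $B$ does not affect the replays in $F$ and leaves $B$
admissible.

Let $\mathcal T$ be the set of triples $(z,A,B)$ with $z\in J'$ and $A,B$
admissible for $z$. By the choice of $F$ and $C$,
\[
|\mathcal T|\ge2^{2N-K}\binom um^h\binom v{m'}^h .
\]
Put two triples in the same \emph{$x$-class} if they have the same $A$ and
$B$ and their inputs differ only inside $A$. Over all inputs $z$, there
are at most $2^{2N}\binom um^h$ pairs $(z,A)$ with $A$ admissible. By the
preceding paragraph they fall into groups of exactly $2^a$ that differ
only inside $A$. There are at most $\binom\ell{m'}^h$ sets $B$. Therefore
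the number of $x$-classes is at most
$2^{2N-a}\binom um^h\binom\ell{m'}^h$, and their average size is at least
\[
2^{a-K}\left(\frac{v-m'}{\ell}\right)^{b}
\ge2^{a-a/k}\left(1-\frac{13}{k^3}\right)^{k^2a}
\ge2^{a-27a/k}\ge2\cdot2^{(1-\varepsilon)a}.
\]
Define $y$-classes symmetrically. The same count shows that their average
size is at least
\[
2^{b-K}\left(\frac{u-m}{\ell}\right)^{a}
\ge2^{b-a/k}\left(\frac\gamma2\right)^{a}
\ge2^{b-(17k\log k+2)a}\ge2\cdot2^{(1-\varepsilon)b},
\]
where the last step uses $b=k^2a$.

Now repeatedly delete what remains of any $x$-class with fewer than
$2^{(1-\varepsilon)a}$ triples left, or of any $y$-class with fewer than
$2^{(1-\varepsilon)b}$ left. Deletions of either kind remove fewer than
$|\mathcal T|/2$ triples in total, so some triple $(z_0,A,B)$ survives.
Let $R$ consist of the inputs $z$ that agree with $z_0$ outside $A$ and
$B$ and for which $(z,A,B)$ survives. Then (1), (3) and the first two
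claims of (2) hold.

Finally, let $(x,y),(x',y')\in R$. The pair $(x,y')$ differs from
$(x',y')$ only inside $A$, so its replays outside $F$ end in the
prescribed states. It differs from $(x,y)$ only inside $B$, so its replays
in $F$ do too. Hence it has the fixed trace and receives the same answer.
\end{proof}

\section{A Hard Context-Free Language}
\label{sec:cfl}

In this section, we consider a variant of the search for a palindromic
prefix. We again pair the first letter of a prefix with the last, the
second with the second last, and so on, but now we count the pairs of ones
modulo two. Let $L$ be the set of binary strings $w[1..|w|]$ that have a
position $p$ with $w[p]=1$ such that
\[
|\{(i,j):i<j,\ i+j=p,\ w[i]=w[j]=1\}|\ \text{ is odd}.
\]
For example, $1011\in L$ and $1101\notin L$. The language is generated by
the following linear grammar with start symbol $Z$, in which $\lambda$ is
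the empty string and $O$ generates the prefix $w[1..p-1]$:
\begin{align*}
Z&\to Z0\mid Z1\mid O1,\\
O&\to0O0\mid0O1\mid1O0\mid1E1,\\
E&\to0E0\mid0E1\mid1E0\mid1O1\mid0\mid1\mid\lambda .
\end{align*}

We will make only a few positions $p$ relevant, so that many strings lie
outside $L$. These positions must still meet every large sumset.

\begin{lemm}
\label{lemm:hit}
For large $N$, there is a set $\Gamma\subseteq[0..2N-1]$ of at most
$\lceil\sqrt N\rceil$ elements that meets $\{i+j:i\in P,\ j\in P'\}$
whenever $P,P'\subseteq[0..N-1]$ both have at least $3N^{4/5}$ elements.
\end{lemm}

\begin{proof}
Choose $M=\lceil\sqrt N\rceil$ elements $s_1,\dots,s_M$ of
$\mathbb Z_{2N}$ independently and uniformly. Let $\chi$ be a non-trivial
character of $\mathbb Z_{2N}$. Hoeffding's inequality~\cite{McD89},
applied to the real and imaginary parts, shows that
$|\sum_t\chi(s_t)|>MN^{-1/5}$ with probability at most
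$4\exp(-N^{1/10}/4)$. So we can fix the $s_t$ such that this happens for
no $\chi$. The number of triples $(i,j,t)$ with $i\in P$, $j\in P'$ and
$i+j\equiv s_t\pmod{2N}$ is
\[
\frac1{2N}\sum_\chi\sum_{i\in P}\chi(i)\sum_{j\in P'}\chi(j)
\sum_t\overline{\chi(s_t)}
\ \ge\ M\left(\frac{|P||P'|}{2N}-N^{-1/5}\sqrt{|P||P'|}\right)>0,
\]
by the Cauchy--Schwarz inequality and Parseval's identity. As
$0\le i+j<2N$, the set $\Gamma=\{s_1,\dots,s_M\}$ is as required.
\end{proof}

\begin{thrm}
\label{thrm:cfl}
Recognizing the linear context-free language $L$ in space $S$ requires
time $\Omega(n\log(n/S)/\log\log(n/S))$.
\end{thrm}

\begin{proof}
Let $d=1$ and $N=\lfloor n/10\rfloor$, and take $\Gamma$ from
Lemma~\ref{lemm:hit}. Given $(x,y)$, define $w[1..10N]$ by
\[
w[3N+i]=x[i],\qquad w[5N+j]=y[j],\qquad w[8N+s]=1\quad(s\in\Gamma),
\]
with zeros elsewhere. Consider the sum of the positions of two ones of
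$w$. If both come from $x$, the sum is in $[6N..8N-1]$, where $w$ has only
zeros. If both come from $y$, or at least one comes from $\Gamma$, the sum
is at least $10N$ and so lies beyond the last one of $w$. Thus only the
pairs with one member from each of $x$ and $y$ matter, and $w\notin L$ iff
\[
\beta_s(x,y)=\sum_{i+j=s}x[i]\,y[j]\bmod2
\]
vanishes for every $s\in\Gamma$. For fixed $x$ these are at most
$|\Gamma|\le S$ homogeneous linear equations in $y$. Hence the set $J$ of
pairs with $w\notin L$ has at least $2^{2N-S}$ elements.

Suppose that time $kN$ suffices, and apply Lemma~\ref{lemm:rect} to $J$.
The algorithm rejects all of $X\times Y$, so every $\beta_s$ with
$s\in\Gamma$ vanishes there. Since $\beta_s$ is bilinear,
\begin{equation}
\label{eq:bil}
\beta_s(x\oplus x',\,y\oplus y')=0
\qquad(s\in\Gamma;\ x,x'\in X;\ y,y'\in Y).
\end{equation}

Let $P$ be the set of all $i$ such that $i$ is the last position at which
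some two strings of $X$ differ. Define $P'$ from $Y$ in the same way.
Distinct strings of $X$ differ on $P$, so
\[
|P|\ge\log|X|\ge(1-\varepsilon)|A|\ge\gamma^2N/4\ge3S\ge3N^{4/5},
\]
and likewise for $P'$. By Lemma~\ref{lemm:hit}, there are $i\in P$ and
$j\in P'$ with $i+j\in\Gamma$. Choose $x,x'\in X$ whose last difference is
at $i$, and $y,y'\in Y$ whose last difference is at $j$. The sum defining
$\beta_{i+j}(x\oplus x',y\oplus y')$ then has exactly one non-zero term,
which contradicts~\eqref{eq:bil}.
\end{proof}

\section{Palindromes with Substitutions}
\label{sec:ham}

In this section, we show that a cheap algorithm cannot certify that $x$ is
uncorrelated with the cyclic shifts of $y$. Let
\[
\Ham_s(x,y)=|\{i:x[i]\ne y[(i+s)\bmod N]\}| .
\]
A \emph{shift} is one of the $\ell$ numbers $0,d,2d,\dots,N-d$. Call
$(x,y)$ \emph{close} if $\Ham_s(x,y)\le N/2-\gamma^4N$ for some shift $s$.

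\begin{lemm}
\label{lemm:close}
If a cheap algorithm gives the same answer on at least half of all pairs,
then it gives that answer on some close pair.
\end{lemm}

\begin{proof}
Let $J$ consist of the pairs that receive this answer and satisfy
$\Ham_s\le N/2+\gamma^4N$ for every shift $s$. The second condition
excludes a fraction at most $N\exp(-2\gamma^8N)\le1/4$ of all pairs,
by~\eqref{eq:par}. So Lemma~\ref{lemm:rect} applies to $J$. Let
$(\xi,\eta)$ be uniform on $R$. By Lemma~\ref{lemm:rect}(3),
\[
H(\xi[A]\mid\eta)\ge(1-\varepsilon)|A|,\qquad
H(\eta[B]\mid\xi)\ge(1-\varepsilon)|B| .
\]

We first find a shift that aligns a large part of $A$ with a part of $B$,
both of nearly full entropy. Let $A_s=\{i\in A:(i+s)\bmod N\in B\}$, and
let $B_s=(A_s+s)\bmod N$, listed in the corresponding order. By
Lemma~\ref{lemm:rect}(1), every position of $A$ lies in exactly $m'$ of
the sets $A_s$, and every position of $B$ in exactly $m$ of the sets
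$B_s$. In particular $\sum_s|A_s|=m'|A|=m|B|$. By Shearer's inequality,
the non-negative numbers
\[
\Delta_s=2|A_s|-H(\xi[A_s]\mid\eta)-H(\eta[B_s]\mid\xi)
\]
have sum at most $2\varepsilon m'|A|$. Hence some shift $s$ satisfies
\[
|A_s|-\frac{\Delta_s}{4\varepsilon}\ge\frac{m'|A|}{2\ell}
\ge\frac{\gamma^3N}{18}.
\]
Fix it and put $t=|A_s|$. Then $t\ge\gamma^3N/18$ and
$\Delta_s\le4\varepsilon t$.

For $(x,y)\in X\times Y$ we can write
\[
\Ham_s(x,y)=f(x)+g(y)+\mu(x,y),
\]
where the three terms count the mismatches at positions
$i\in A\setminus A_s$, $i\notin A$ and $i\in A_s$, respectively. The first
depends only on $x$ and the second only on $y$, because the bits outside
$A$ and $B$ are fixed. The third is the Hamming distance between $x[A_s]$
and $y[B_s]$. The pair $(f(\xi),g(\eta))$ takes at most $(N+1)^2$ values,
so conditioning on it increases $\Delta_s$ by at most
$4\log(N+1)\le\varepsilon t$ on average. Thus there is a non-empty
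$R'\subseteq R$ on which $f$ and $g$ are constant and such that, for
$(\xi,\eta)$ uniform on $R'$,
\begin{equation}
\label{eq:ent}
H(\xi[A_s]\mid\eta)\ge39t/40,\qquad H(\eta[B_s]\mid\xi)\ge39t/40 .
\end{equation}

A Hamming ball of radius $t/3$ in $\{0,1\}^t$ has at most $2^{0.92t}$
elements. By~\eqref{eq:ent}, some $(x_0,y_0)\in R'$ therefore has
$\mu(x_0,y_0)>t/3$. Also by~\eqref{eq:ent}, the sets of values of
$\xi[A_s]$ and of $\eta[B_s]$ each have density at least $2^{-t/40}$ in
$\{0,1\}^t$. If $z$ is the mean distance from a uniform point to such a
set, the bounded differences inequality gives
$2^{-t/40}\le\exp(-2z^2/t)$, so $z\le t/10$. By the triangle inequality,
the two sets contain points at distance at most $t/5$. In other words,
$\mu(x_1,y_1)\le t/5$ for some first component $x_1$ and some second
component $y_1$ of $R'$. Now
\[
\Ham_s(x_1,y_1)\le\Ham_s(x_0,y_0)-\frac{2t}{15}
\le\frac N2+\gamma^4N-\frac{\gamma^3N}{135}\le\frac N2-\gamma^4N .
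\]
So $(x_1,y_1)$ is close, and it receives the same answer by
Lemma~\ref{lemm:rect}(2).
\end{proof}

\begin{thrm}
\label{thrm:pal}
Deciding in space $S$ whether $\PL_e(w)\le2$, for a binary string $w$ and
an integer $e$, requires time $\Omega(n\log(n/S)/\log\log(n/S))$. This
holds even if we are promised that otherwise $\PL_e(w)>|w|^{2/5}$.
\end{thrm}

\begin{proof}
Let $d=1$, $N=\lfloor n/2\rfloor$ and $e=\lfloor N/2-\gamma^4N\rfloor$.
Define $w[0..2N-1]$ by $w[2i]=x[i]$ and $w[2j+1]=y[-j\bmod N]$. Let
$\err(u)$ be the number of substitutions needed to make a string $u$ a
palindrome.

Cut $w$ after its first $(2-2s)\bmod2N$ letters. Two positions mirror each
other in one of the two factors iff their sum is congruent to $1-2s$
modulo $2N$. This pairs $x[i]$ with $y[(i+s)\bmod N]$, so the two values
of $\err$ add up to $\Ham_s(x,y)$. Hence $\PL_e(w)\le2$ for close pairs.

If $(x,y)$ is uniform, so is $w$. For a substring $u$ at a fixed location,
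$\err(u)$ is then a sum of $\lfloor|u|/2\rfloor$ independent uniform bits.
It is below $|u|/4-\rho$, where $\rho=\sqrt{n\ln n}+1$, with probability
at most $n^{-4}$. For at least half of all pairs this happens for no
substring. Turning such a $w$ into a product of $j$ palindromes takes at
least $N/2-j\rho$ substitutions, so
$\PL_e(w)\ge\gamma^4N/\rho>n^{2/5}$ by~\eqref{eq:par}. By
Lemma~\ref{lemm:close}, no cheap algorithm separates these pairs from the
close ones.
\end{proof}

\section{Insertions and Deletions}
\label{sec:edit}

We now turn to the edit distance $\ED$, with unit costs for insertions,
deletions and substitutions, and to the length $\LCS$ of a longest common
subsequence. We treat both through
\[
\ID(P,W)=\tfrac12(|P|+|W|)-\LCS(P,W)\le\ED(P,W).
\]
Insertions and deletions remove a constant fraction of the mismatches
between random strings, which would hide the small gap of
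Lemma~\ref{lemm:close}. To prevent this, we label the positions with a
periodic string that aligns well with itself only at multiples of its
period. This is the reason for the columns in Section~\ref{sec:rect}.

Let $\sigma$ map the integers to letters and have period $D$. A
\emph{matching} is a sequence of pairs $(p,q)$, strictly increasing in
both coordinates, with $\sigma(p)=\sigma(q)$. A pair is \emph{in phase} if
$p\equiv q\pmod D$. The following is a periodic form of the self-matching
property of~\cite{HS17}.

\begin{lemm}
\label{lemm:sync}
There is a finite alphabet $\Sigma$ such that, for every $D$, some
$\sigma\colon\mathbb Z\to\Sigma$ with period $D$ has the following
property. If all coordinates of a matching lie in an interval of $g$
integers and no pair is in phase, then the matching has at most $g/8$
pairs.
\end{lemm}

\begin{proof}
Let $|\Sigma|=64^{48}$ and choose $\sigma(0),\dots,\sigma(D-1)$
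independently and uniformly. Call an interval of length $g\le D$
\emph{bad} if it contains a matching of more than $g/48$ pairs, none in
phase. The interval contains at most $4^g$ increasing sequences of pairs.
An increasing partial map without fixed points has no cycles. So a given
sequence of $t$ pairs, none in phase, is a matching with probability
$|\Sigma|^{-t}$. Thus the interval is bad with probability at most
$4^g64^{-g}=16^{-g}$.

We identify intervals that differ by a multiple of $D$. An interval of
length $g$ then shares residues with at most $g+g'-1\le gg'$ intervals of
length $g'$. Since $\sum_{g'\ge1}g'8^{-g'}<1/2$, we have
\[
16^{-g}\le8^{-g}\prod_{g'\ge1}(1-8^{-g'})^{gg'} .
\]
This is the hypothesis of the general Lov\'asz local lemma~\cite{AS16}
with weight $8^{-g}$ for each interval of length $g$. Hence some $\sigma$
has no bad interval.

An interval of length $g>D$ meets at most $3g/D$ blocks $[jD..jD+D-1]$. A
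matching in it splits into at most $6g/D$ parts, in each of which both
coordinates stay within one block each. After translating both blocks to
$[0..D-1]$, we see that each part has at most $D/48$ pairs. The total is
at most $g/8$.
\end{proof}

Let $d=\gamma^{-8}$ and $D=4d$, and let $N$ be the largest multiple of $d$
with $48N\le n$. By~\eqref{eq:par}, $N\ge n/50$. Take $\sigma$ from
Lemma~\ref{lemm:sync}. For $0\le p<4N$ and for all integers $q$, define
\[
P[p]=\begin{cases}(\sigma(p),x[p/4])&\text{if }4\mid p,\\
(\sigma(p),0)&\text{otherwise,}\end{cases}
\quad
Q[q]=\begin{cases}(\sigma(q),y[(q/4)\bmod N])&\text{if }4\mid q,\\
(\sigma(q),0)&\text{otherwise.}\end{cases}
\]
The \emph{text} is $Q[0..8N-1]$, and a \emph{window} is a possibly empty
substring of the text. For a shift $s$, the window $Q[4s..4s+4N-1]$ is at
Hamming distance $\Ham_s(x,y)$ from $P$. So every close pair has a window
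$W$ with
\begin{equation}
\label{eq:yes}
\ID(P,W)\le\ED(P,W)\le N/2-\gamma^4N .
\end{equation}

\begin{lemm}
\label{lemm:far}
For at least half of all pairs $(x,y)$, every window $W$ satisfies
$\ID(P,W)\ge N/2-\tfrac23\gamma^4N$.
\end{lemm}

\begin{proof}
An \emph{offset function} assigns a multiple $\delta(p)$ of $D$ to each
$p\in[0..4N-1]$, with $|\delta(0)|\le8N$. Put
\[
M(\delta)=|\{p:P[p]\ne Q[p+\delta(p)]\}|,\qquad
V(\delta)=\sum_{p=1}^{4N-1}|\delta(p)-\delta(p-1)| .
\]
We claim that for every pair $(x,y)$ and every window $W$, either
$\ID(P,W)\ge N$ or some offset function satisfies
\begin{equation}
\label{eq:off}
\ID(P,W)\ge M(\delta)+V(\delta)/16-2 .
\end{equation}

A longest common subsequence of $P$ and $W$ gives a matching $(p,q)$
between positions of $P$ and of $Q$. Suppose first that no pair is in
phase, and let $G=\max(|P|,|W|)\ge4N\ge D$. Translating $W$ by a multiple
of $D$ puts all coordinates in an interval of length $2G$. By
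Lemma~\ref{lemm:sync}, $\LCS(P,W)\le G/4$, so $\ID(P,W)\ge G/4\ge N$.

Otherwise, call the pairs that are in phase \emph{anchors}. Let
$\delta(p)=q'-p'$, where $(p',q')$ is the last anchor with $p'\le p$, or
the first anchor if there is none. The anchors cut $P$ and $W$ into
corresponding gaps: inner gaps between consecutive anchors, and two outer
gaps. Consider a gap with $g$ letters of $P$ and $g'$ letters of $W$, and
let $G=\max(g,g')$. Translating by the offset of an adjacent anchor puts
both sides of the gap in one interval of length $G$. So the gap contains
at most $G/8$ matched pairs and contributes at least
$(g+g')/2-\lfloor G/8\rfloor\ge3G/8$ to $\ID(P,W)$. It contributes at most
$\lceil g/4\rceil$ to $M(\delta)$, since only multiples of four can be
mismatches. Anchors contribute to neither quantity. There are three cases.
\begin{enumerate}
\item[(1)] An inner gap with $g=g'$ leaves $\delta$ unchanged. Its
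contribution to $\ID$ is at least
$g-\lfloor g/8\rfloor\ge\lceil g/4\rceil$.
\item[(2)] An inner gap with $g\ne g'$ changes $\delta$ by $g'-g$, a
multiple of $D$. Then $G\ge|g'-g|\ge16$, and the contribution is at least
$3G/8\ge\lceil g/4\rceil+|g'-g|/16$.
\item[(3)] An outer gap leaves $\delta$ unchanged and contributes at least
$3G/8\ge\lceil g/4\rceil-1$.
\end{enumerate}
Summing over the gaps proves~\eqref{eq:off}.

Now fix $y$ and let $x$ be uniform. For fixed $\delta$, the number
$M(\delta)$ is a sum of $N$ independent uniform bits. With
$\theta=D^{-1/2}=\gamma^4/2$, the bounded differences inequality gives
\[
\Pr\bigl[M(\delta)+V(\delta)/16\le N/2-\theta N\bigr]
\le\exp\bigl(-7\theta^2N/8-\theta V(\delta)/16\bigr).
\]
An offset function is determined by $\delta(0)$ and its successive
differences. As $D$ is large,
\[
\sum_\delta\exp(-\theta V(\delta)/16)
\le17N\Bigl(1+2\sum_{j\ge1}\exp(-j\sqrt D/16)\Bigr)^{4N}
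\le17N\exp(\theta^2N/8).
\]
So the event above occurs for some $\delta$ with probability at most
$17N\exp(-3\theta^2N/4)$, which is below $1/2$ by~\eqref{eq:par}. For all
other $x$, the claim gives
$\ID(P,W)\ge N/2-\gamma^4N/2-2\ge N/2-\tfrac23\gamma^4N$ for every window.
\end{proof}

\begin{thrm}
\label{thrm:edit}
There is a fixed finite alphabet over which each of the following problems
requires time $\Omega(n\log(n/S)/\log\log(n/S))$ in space $S$:
\begin{enumerate}
\item[\rm(1)] deciding whether a text has a substring within edit distance
$e$ of a pattern;
\item[\rm(2)] computing the edit distance of two strings;
\item[\rm(3)] computing the length of a longest common subsequence of two
strings;
\item[\rm(4)] computing the length of a longest palindromic subsequence of
a string.
\end{enumerate}
\end{thrm}

\begin{proof}
The alphabet is $\Sigma\times\{0,1\}$ together with two new letters $\$$
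and $\#$. By Lemma~\ref{lemm:close}, no cheap algorithm separates the
pairs of Lemma~\ref{lemm:far} from the close pairs. By~\eqref{eq:yes},
problem (1) with $e=\lfloor N/2-\gamma^4N\rfloor$ separates them. Since
$\gamma^4N/3>2$, so does any estimate of $\min_W\ED(P,W)$ or
$\min_W\ID(P,W)$ with additive error at most one. We obtain such an
estimate from each of the other problems. Write $Q_0$ for the text.

(2) Let $P_1=\$^{8N}P\,\$^{8N}$. An alignment of $P_1$ with $Q_0$ splits
the text as $Q_0=UWU'$, and
$\ED(\$^{8N},U)=\ED(\$^{8N},U')=8N$. Hence
$\ED(P_1,Q_0)=16N+\min_W\ED(P,W)$.

(3) Let $P_2=\$^{4N}P\,\$^{4N}$, and obtain $Q_2$ from $Q_0$ by inserting
$\$$ after every second letter. Then $\LCS(P_2,Q_2)$ is the maximum, over
the substrings $W'$ of $Q_2$, of $\LCS(P,W')$ plus the number of letters
$\$$ outside $W'$. Deleting the letters $\$$ from $W'$ leaves a window
$W$, and their number differs from $|W|/2$ by at most one. Every window
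arises in this way. Hence $\LCS(P_2,Q_2)$ differs from
$6N-\min_W\ID(P,W)$ by at most one.

(4) Let $w=P_2\,\#^{24N}Q_2^R$, a string of length $48N$. A palindromic
subsequence without $\#$ has length at most $24N$. One with $\#$ has the
form $U\#^jU^R$, where $U$ is a common subsequence of $P_2$ and $Q_2$.
Hence the longest has length $24N+2\LCS(P_2,Q_2)$, and we are back in
case (3).

In every case the instance has total length at most $48N\le n$, and each
of its letters depends on at most one bit of $(x,y)$. So the time exceeds
$kN=\Omega(\Lambda)$.
\end{proof}

\end{document}
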